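# Pfaffian correlations and asymptotics of large random groves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Groves are the spanning forests of a triangular grid counted by the cube recurrence. Petersen and Speyer proved that a large uniformly random grove is frozen outside a circle. They left open the statistics inside the circle and the fluctuations of the frozen boundary. We show that the edges of a random grove form a Pfaffian point process, whose kernel is built from that of Vuletić's shifted Schur process specialized at the cube roots of unity. We use it to find the local limit at every point inside the circle and to prove that the frozen boundary has Tracy–Widom fluctuations of order $n^{1/3}$.

## 1. Introduction

This paper is about *groves*, the spanning forests that Carroll and Speyer [CS] attached to the cube recurrence. Here is one of order 4:

```
        o

      o---o

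    o---o---o
       /
  o   o   o---o
   \   \   \
o   o   o   o   o
```

Let $\varepsilon_1,\varepsilon_2,\varepsilon_3$ be the standard basis of $\mathbb Z^3$. The grid $T_n$ has vertices $x\in\mathbb Z_{\ge0}^3$ with $x_1+x_2+x_3=n$, and two vertices are adjacent if they differ by some $\varepsilon_j-\varepsilon_k$. *Side $j$* is the set $x_j=0$, and *corner $j$* is $n\varepsilon_j$. An edge has *type $k$* if it is parallel to side $k$.

Divide the boundary vertices into classes. For each $j$ and each $m>n/2$, the boundary vertices with $x_j=m$ form a class. If $n$ is even, the three midpoints of the sides form one more class. A *grove of order $n$* is a spanning forest of $T_n$ in which the boundary vertices of each tree form exactly one class. There are $3^{\lfloor n^2/4\rfloor}$ groves [CS]. We choose one uniformly and write $\rho(e_1,\dots,e_m)$ for the probability that it contains the edges $e_1,\dots,e_m$.

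To describe positions, put $a_j=e^{2\pi ij/3}$ and $p(\xi)=\xi_1a_1+\xi_2a_2+\xi_3a_3$ for $\xi_1+\xi_2+\xi_3=1$. The rescaled grid becomes the triangle with vertices $a_j$, and its inscribed circle is $|p|=1/2$.

Petersen and Speyer [PS] proved that a large grove is frozen outside this circle. They asked for the statistics inside it, and for a description of the frozen boundary like Johansson's for the Aztec diamond. For the Aztec diamond both questions are settled, see [CEP], [CJY], [J].

For groves, Baryshnikov and Pemantle [BP] found the asymptotics of the one-point creation rates, and George [G] found arctic curves for periodic weights. Kenyon and Wilson [KW] wrote the number of groves as a Pfaffian. Kenyon [K2] constructed the natural candidates for local limits, a family of determinantal forests on the infinite lattice. As far as we know, neither the local limit nor the order of the boundary fluctuations has been established. We obtain both.

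The idea comes from the shifted Schur process of Vuletić [V]. There a Wick formula for neutral fermions gives Pfaffian correlations with the kernel $\frac{z-w}{2(z+w)}J(z)J(w)$, where $J$ is a product of factors $\frac{1+xz}{1-xz}$. The same kernel governs groves if the variables $x$ are taken to be cube roots of unity. Set
$$
r_j(z)=\frac{z+a_j}{z-a_j},\qquad J(x,z)=\prod_{j=1}^3r_j(z)^{x_j},\qquad \Pi(z,w)=\kappa\,\frac{z-w}{2(z+w)},\qquad \kappa=\frac{i}{2\sqrt3}.
$$
We write $\oint_jh(z)$ for the integral of $h(z)\frac{dz}{2\pi iz}$ over a small counterclockwise circle around $a_j$. For $j,k\in\{1,2\}$, and for $d\in\mathbb Z^3$ with sum zero, define
$$
D_{jk}(x,y)=\oint_j\oint_k\Pi(z,w)J(x,z)J(y,w),\qquad
C(d)=\begin{cases}\ \ \kappa\oint_2J(d,w)&d_3\ge0,\\ -\kappa\oint_1J(-d,z)&d_3\le0.\end{cases}
$$
In $D_{jk}$ the variable $z$ goes around $a_j$ and $w$ around $a_k$. Finally, put
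$$
G_{11}=D_{11},\qquad G_{22}=D_{22},\qquad G_{12}(x,y)=-G_{21}(y,x)=D_{12}(x,y)+C(y-x).
$$
The term $C$ is a residue at $z=-w$. It reflects a nesting of contours, as in [V], with $x_3$ playing the role of time. Orient the edges arbitrarily, and let $\nabla_eh=h(x')-h(x)$ for $e=(x,x')$.

**Theorem A.** *Let $n\ge2$, and let $e_1,\dots,e_m$ be distinct edges of $T_n$ that do not lie on its sides. Then*
$$\rho(e_1,\dots,e_m)=\operatorname{Pf}M,$$
*where $M$ has rows and columns $(e_1,1),(e_1,2),\dots,(e_m,1),(e_m,2)$ and entries*
$$M\big((e,j),(f,k)\big)=\nabla_e^x\nabla_f^y\,G_{jk}(x,y).$$

Edges on the sides never occur in a grove. As an example, the edge joining the two neighbors of a corner has probability $1-3^{1-n}$.

By rotational symmetry it is enough to study the points $p=|p|e^{i\psi}$ with $|\psi|\le\pi/3$, that is, with $\xi_3\ge\xi_1,\xi_2$. For $|p|\le1/2$ define $\beta\ge0$ and $\zeta,\zeta^*$ by
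$$
\cosh2\beta=\frac1{2|p|},\qquad \zeta=e^{-\beta+i(\pi-\psi)/2},\qquad \zeta^*=1/\bar\zeta .
$$
For $p=0$ this means $\zeta=0$ and $\zeta^*=\infty$.

**Theorem B.** *Let $x^{(n)}\in T_n$ satisfy $x^{(n)}_3\ge x^{(n)}_1,x^{(n)}_2$ and $p(x^{(n)}/n)\to p$, where $|p|<1/2$. Then for any distinct edges $e_1,\dots,e_m$ of the lattice $x_1+x_2+x_3=0$,*
$$\lim_{n\to\infty}\rho(x^{(n)}+e_1,\dots,x^{(n)}+e_m)=\det[K_\zeta(e_j,e_k)]_{j,k=1}^m,$$
*where*
$$
K_\zeta(e,f)=\nabla_e^x\nabla_f^y\,C(y-x)+\frac1{4\sqrt3\,\pi}\int_\zeta^{\zeta^*}\nabla_e^x\nabla_f^y\,J(x-y,z)\,\frac{dz}z .
$$
*The path lies in the sector $\pi/3\le\arg z\le2\pi/3$ and avoids $a_1$ and $-a_2$.*

These limits are the determinantal forests of [K2], and at the center the limit is the uniform spanning tree (see Section 4.2). The case $m=1$ is an arctangent law, analogous to that of [CEP].

**Corollary.** *At a point $\xi$ inside the circle, the limiting probability of an edge of type $k$ is*
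$$\frac12+\frac1\pi\arctan\frac{2\xi_k-1}{\sqrt{4(\xi_1\xi_2+\xi_2\xi_3+\xi_3\xi_1)-1}}.$$

We turn to the boundary. The edges of type 3 are $e_b=(b+\varepsilon_2,b+\varepsilon_1)$, $b\in T_{n-1}$. Call $e_b$ *frozen* if the grove contains every $e_v$ with $v_1\le b_1$ and $v_2\le b_2$. The frozen edges form a random Young diagram in corner 3. Let $F_2$ be the GUE Tracy–Widom distribution function.

**Theorem C.** *Let $b=b^{(n)}\in T_{n-1}$ satisfy*
$$
p\Big(\frac b{n-1}\Big)=e^{i\psi_n}\Big(\frac12+s_n\Big(\frac{\cos(3\psi_n/2)}{2n}\Big)^{2/3}\Big),
$$
*where $\psi_n\to\psi\in(-\pi/3,\pi/3)$ and $s_n\to s$. Then $\operatorname{Prob}(e_b\text{ is frozen})\to F_2(s)$.*

This covers the whole circle except its three points of tangency. We do not treat those points, or joint fluctuations at several boundary points.

Several tools have earlier sources. Fermionic integrals for forests appear in [CJSSS], and our boundary conditions are a fermionic form of the three-colored boundary of [KW]. The functions $J(\cdot,z)$ are the discrete exponentials of [K1]. A link with neutral fermions is to be expected, because the cube recurrence is Miwa's discrete BKP equation [M]. The saddle point argument follows the plan of [OR] and [V]. The reduction in Section 3 is in the spirit of [BCR], and a Pfaffian degenerating to $F_2$ occurs in [TW2].

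Section 2 proves Theorem A. Section 3 gives an exact formula for the probability that an edge is frozen. Section 4 contains the asymptotic analysis. Standard facts are collected in Section 5.

## 2. The grove process

### 2.1. The measure

Fix $n\ge2$. Let $V$ be the set of vertices of $T_n$ other than the corners, and $E$ the set of edges that do not lie on a side. An edge on a side joins two different classes, so groves are subsets of $E$. Put $\eta=1$ if $n$ is even and $\eta=0$ if $n$ is odd.

Let $\mathcal F$ be the space of pairs $f=(f_1,f_2)$ of complex functions on $V$ such that

- $f_1=0$ on side 1 and $f_2=0$ on side 2;
- $f_1+f_2$ equals a constant $\gamma(f)$ on side 3, with $\gamma(f)=0$ if $n$ is odd.

Then $\dim\mathcal F=2|V|-3(n-1)+\eta$. Let $\theta_j(x)\in\mathcal F^*$ be the functional $f\mapsto f_j(x)$. In the exterior algebra of $\mathcal F^*$ put
$$A_{xy}=(\theta_1(y)-\theta_1(x))(\theta_2(y)-\theta_2(x)).$$
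These elements commute and have square zero. A grove has $(3(n-1)-\eta)/2$ trees in $V$, and hence $\frac12\dim\mathcal F$ edges.

**Proposition 2.1.** *Let $S\subset E$ have $\frac12\dim\mathcal F$ elements. If $S$ is not a grove, then $\prod_{e\in S}A_e=0$. For all groves this product is the same nonzero element.*

*Proof.* The product is nonzero exactly when the functionals $\nabla_e\theta_1,\nabla_e\theta_2$, $e\in S$, are linearly independent. Equivalently, no nonzero $f\in\mathcal F$ is constant on every component of $(V,S)$.

Suppose the product is nonzero. Then $S$ has no cycle. No component contains two vertices of the same side, since the boundary condition would give a linear relation. Every component meets at least two sides. Otherwise one of the values $(0,1)$, $(1,0)$, $(1,-1)$, placed on that component and extended by zero, would give a nonzero element of $\mathcal F$.

There are $(3(n-1)-\eta)/2$ components and $3(n-1)$ side vertices, so exactly $\eta$ components meet three sides. A component meeting two sides cuts off their common corner. By planarity, the side vertices between it and the corner are joined among themselves, in pairs lying on different sides. Its two side vertices are therefore equally far from the corner. Each side has $n-1$ vertices, so each corner is cut off by $(n-1-\eta)/2$ nested components. Thus $S$ is a grove.

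Conversely, let $S$ be a grove and let $f\in\mathcal F$ be constant on its trees. If there is a tree meeting three sides, then $f=0$ on it, so $\gamma(f)=0$ for every $n$. Each tree now imposes two independent conditions, and $f=0$. The product is therefore nonzero.

To compute it, fix a root in each class and let $o(x)$ be the root of the tree containing $x$. Passing from differences along edges to differences from the root is a change of basis of determinant $\pm1$, applied to both $\theta_1$ and $\theta_2$. Hence
$$\prod_{e\in S}A_e=\prod_{x\ne o(x)}A_{o(x)x}.$$
The factors with $x$ on a side do not depend on the grove. Their product has degree $3(n-1)+\eta$, the top degree in the boundary variables. For interior $x$ we may therefore replace $A_{o(x)x}$ by $\theta_1(x)\theta_2(x)$. The result does not depend on $S$. ∎

Let $\Omega=\sum_{e\in E}A_e$, and let $\langle\cdot\rangle$ be the Gaussian expectation defined by $\Omega$ (Section 5.1). Since $e^\Omega=\prod_e(1+A_e)$, the proposition shows that $\Omega$ is nondegenerate and that
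$$\rho(e_1,\dots,e_m)=\langle A_{e_1}\cdots A_{e_m}\rangle.\tag{2.1}$$

### 2.2. Correlation functions

Let $\Delta h(x)=\sum_{y\sim x}(h(x)-h(y))$ be the Laplacian of the infinite triangular lattice. We will use $J(x,-z)=J(-x,z)$ and the function
$$
H(z)=\frac{r_1(z)+r_2(z)}{r_3(z)}=\frac{2(z-1)^2}{(z-a_1)(z-a_2)},\qquad H(0)=H(\infty)=2 .
$$
The sum of $J(\cdot,z)$ over the two neighbors $x+\varepsilon_1-\varepsilon_3$ and $x+\varepsilon_2-\varepsilon_3$ of $x$ is $J(x,z)H(z)$.

*Proof of Theorem A.* By (2.1) and Wick's formula (5.1), it suffices to show that $\langle\theta_j(x)\theta_k(y)\rangle=G_{jk}(x,y)$. Fix $k$ and $y\in V$, and put $g_j(x)=G_{jk}(x,y)$ for all $x\in\mathbb Z^3$ with sum $n$. Lemma 2.2 below gives
$$
\Delta g_1=\delta_{k2}\,\delta_y,\qquad \Delta g_2=-\delta_{k1}\,\delta_y,\qquad g_j(x)=0\ \text{ if }x_j\le0.\tag{2.2}
$$
For the last statement, note that $J(x,z)$ has no pole at $a_j$ when $x_j\le0$, and use the support of $C$.

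If $x_3\le0$, the definition of $C$ gives, for both values of $k$,
$$
g_1(x)+g_2(x)=\oint_kJ(y,w)\sum_{z=a_1,a_2,-w}\operatorname{Res}\ \Pi(z,w)J(x,z)\frac{dz}z .
$$
For $x$ on side 3, the only other poles in $z$ are $0$ and $\infty$. Hence
$$g_1(x)+g_2(x)=\gamma:=\kappa\,\frac{1+(-1)^n}2\oint_kJ(y,w).\tag{2.3}$$
Replacing $J(x,z)$ by $J(x,z)H(z)$ in this computation shows that the values of $g_1+g_2$ at the two neighbors of $x$ outside the triangle add up to $2\gamma$.

By (2.2) and (2.3), $(g_1,g_2)\in\mathcal F$. Since $G_{jk}(x,y)=-G_{kj}(y,x)$, the function $G$ defines a skew-symmetric form on $\mathcal F^*$.

By (5.2), the true covariance satisfies, for all $f\in\mathcal F$,
$$
f_k(y)=\sum_{e\in E}\big(\nabla_ef_2\,\nabla_eg_1-\nabla_ef_1\,\nabla_eg_2\big).\tag{2.4}
$$
We check this for $G$ when $\gamma(f)=0$. Summation by parts turns the right side into
$$\sum_{x\in V}\big(f_2\,\Delta_Eg_1-f_1\,\Delta_Eg_2\big)(x),$$
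where $\Delta_E$ is the Laplacian of the graph $(V,E)$. In every term $\Delta_E$ may be replaced by $\Delta$:

- At an interior vertex the two operators agree.
- On side 1 we have $f_1=0$, and $g_1$ vanishes at $x$ and at its four omitted neighbors. Side 2 is similar.
- On side 3 the term is $-f_1\Delta_E(g_1+g_2)$. The four omitted neighbors contribute zero, by (2.3) and the sentence following it.

Now (2.2) gives (2.4).

The difference between $G$ and the true covariance is thus a skew-symmetric form whose radical contains $\{\iota_f\Omega:\gamma(f)=0\}$. This subspace has codimension at most one. A skew-symmetric form has even rank, so the difference is zero. ∎

**Lemma 2.2.** *The function $x\mapsto J(x,z)$ is harmonic. The function $C$ is well defined, vanishes unless $d_2>0>d_1$, and satisfies $\Delta C=\delta_0$.*

*Proof.* We have $\sum_jr_j=3\frac{z^3+1}{z^3-1}$ and $\sum_jr_j^{-1}=3\frac{z^3-1}{z^3+1}$. Their product is 9, so $\sum_{j\ne k}r_j/r_k=6$. This is harmonicity.

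Let $I[h]$ be the sum of the residues of $h(w)\,dw/w$ at $a_2$ and $-a_1$. The first expression for $C(d)$ exceeds the second by $\kappa I[J(d,\cdot)]$.

Let $d_3=0$. If $d_2\le0$, then $J(d,\cdot)$ has no pole at these two points. If $d_2>0$, they are its only poles, and it takes equal values at $0$ and $\infty$. In both cases $I[J(d,\cdot)]=0$, so the two expressions agree.

The first expression vanishes unless $d_2>0$, and the second vanishes unless $d_1<0$. Together with the sign of $d_3$, this gives the support.

Both expressions are harmonic, so $\Delta C(d)=0$ for $d_3\ne0$. For $d_3=0$ we get $\Delta C(d)=\kappa I[J(d,\cdot)H]$. The argument just given shows that this vanishes if $d_2\ne0$. Finally,
$$I[H]=\frac{2(a_2-1)^2}{a_2(a_2-a_1)}=-2\sqrt3\,i=\frac1\kappa .\qquad∎$$

## 3. The frozen corner

Theorem A expresses the probability that $e_b$ is frozen as a Pfaffian of size of order $n^2$. We rewrite it in a form suited to asymptotics. Put
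$$X(z)=\frac{r_3(z)}{r_1(z)},\qquad Y(z)=\frac{r_3(z)}{r_2(z)},$$
$$
\mu(z,w)=-\frac{2(z+a_2)(w+a_1)(a_2z+a_1w)}{(z+a_1)(w+a_2)(z+w)\big(1-X(z)Y(w)\big)^2},
$$
$$
B(z,w)=\mu(z,w)\,(r_1-r_2)(z)\,(r_1-r_2)(w)\,J(b,z)J(b,w).
$$

**Proposition 3.1.** *For $b\in T_{n-1}$ with $b_3\ge1$,*
$$
\operatorname{Prob}(e_b\text{ is frozen})=\sum_{m\ge0}\frac1{m!}\oint\!\cdots\!\oint\operatorname{Pf}\big[\Pi(t_j,t_k)\big]_{j,k=1}^{2m}\prod_{l=1}^mB(z_l,w_l),
$$
*where $(t_1,\dots,t_{2m})=(z_1,w_1,\dots,z_m,w_m)$, each $z_l$ is integrated by $\oint_1$, and each $w_l$ by $\oint_2$. Moreover,*
$$\lim_{w\to-z}(z+w)B(z,w)=z/\kappa.\tag{3.1}$$

*Proof.* In independent variables $X,Y$, the symbol of $\Delta$ is
$$P=6-X-X^{-1}-Y-Y^{-1}-XY-(XY)^{-1}.$$
Put $Q=-XYP=(1-XY)^2+X(1-Y)^2+Y(1-X)^2$. Lemma 2.2 says that $P(X(z),Y(-z))=0$ and that, as a power series,
$$\sum_dC(d)X^{-d_1}Y^{d_2}=\frac1P=-\frac{XY}Q.\tag{3.2}$$

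Let $R=\{v\in T_{n-1}:v_1\le b_1,\ v_2\le b_2\}$, and apply Theorem A to the edges $e_v$, $v\in R$. By (3.2), the contribution $L(v,v')$ of $C$ to the entry $((e_v,1),(e_{v'},2))$ is the coefficient of $X^{v_1-v_1'}Y^{v_2'-v_2}$ in $(1-XY)^2/Q$.

So $L$ is unitriangular for the order in which $v\preceq v'$ means $v_1\ge v_1'$ and $v_2\le v_2'$. The set $R$ contains every point lying between two of its points in this order. Hence $L^{-1}$ is obtained in the same way from $Q/(1-XY)^2$.

Replace the row and column $(e_v,2)$ by $\sum_{v'}L^{-1}(v',v)\,(e_{v'},2)$. This preserves the Pfaffian and turns the contribution of $C$ into the standard symplectic matrix. Expansion (5.3) now gives the stated formula, with $B$ replaced by
$$
\sum_{v,v'\in R}L^{-1}(v',v)\,\nabla_{e_v}J(\cdot,z)\,\nabla_{e_{v'}}J(\cdot,w).
$$

Here $\nabla_{e_v}J(\cdot,z)=J(v,z)(r_1-r_2)(z)$. Write
$$v_1'=b_1-s,\quad v_1=v_1'-k,\quad v_2=b_2-t,\quad v_2'=v_2-l.$$
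We may let $s,t,k,l$ range over all nonnegative integers. Indeed, each added term has $v_1<0$ or $v_2'<0$, so it has no pole at $z=a_1$ or no pole at $w=a_2$. Since $X(a_1)=Y(a_2)=0$, the series converges on small contours. Its sum is $B$ with $\mu$ replaced by
$$
\frac{Q(X(z),Y(w))}{\big(1-X(z)Y(w)\big)^2\,\big(1-X(z)X(w)\big)\big(1-Y(z)Y(w)\big)}.\tag{3.3}
$$

It remains to simplify (3.3). As a polynomial in $Y$, $Q(X(z),Y)$ has constant term $1+X(z)$, leading coefficient $X(z)(1+X(z))$, and the root $1/Y(z)$. Therefore
$$Q(X(z),Y)=\big(1+X(z)\big)\big(1-Y(z)Y\big)\big(1-X(z)Y/Y(z)\big).$$
Direct calculation gives
$$
1+X(z)=\frac{2(z-a_2)(z+a_2)}{(z+a_1)(z-1)},\qquad
1-X(z)X(w)=\frac{2(a_1-1)(z+w)(zw-a_1)}{(z+a_1)(z-1)(w+a_1)(w-1)},
$$
$$
1-\frac{X(z)Y(w)}{Y(z)}=\frac{2(a_1-a_2)(a_1z+w)(zw-a_1)}{(z+a_1)(z-a_2)(w+a_2)(w-1)}.
$$
These show that (3.3) equals $\mu$.

For (3.1), put $g=r_2(z)/r_1(z)$. At $w=-z$ we have $J(b,z)J(b,w)=1$ and
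$$(z+w)\mu=\frac{2(a_1-a_2)zg}{(1-g)^2},\qquad (r_1-r_2)(z)\,(r_1-r_2)(w)=-\frac{(1-g)^2}g.$$
The product is $-2\sqrt3\,iz=z/\kappa$. ∎

## 4. Asymptotics of large random groves

### 4.1. The contours

For a point $\xi$ with $p(\xi)=|p|e^{i\psi}$, put $S(z)=\sum_j\xi_j\log r_j(z)$ and $u=\operatorname{Re}S$. Then $u(-z)=-u(z)$ and $u(1/\bar z)=u(z)$. For $z=e^{i\varphi}$ we have $d\log r_j/d\varphi=-1/\sin(\varphi-2\pi j/3)$. Adding these, we obtain
$$
\frac{dS}{d\delta}=\frac{1-2|p|\cos2\delta}{\cos(3\delta-3\psi/2)},\qquad z=e^{i((\pi-\psi)/2+\delta)}.\tag{4.1}
$$
So for $|p|\le1/2$ the critical points are $\pm\zeta$ and $\pm\zeta^*$. Define closed subsets of the Riemann sphere by
$$
V_1=\{z:\ \tfrac\pi3\le\arg z\le\tfrac{5\pi}6,\ |X(z)|\le|X(\zeta)|\},
$$
$$
V_2=\{w:\ -\tfrac{5\pi}6\le\arg w\le-\tfrac\pi3,\ |Y(w)|\le|Y(-\zeta)|\}.
$$
Let $\Gamma_1,\Gamma_2$ be their positively oriented boundaries. Distances and lengths below are spherical.

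**Lemma 4.1.** *Let $|p|\le1/2$, $|\psi|\le\pi/3$, and let all $\xi_j$ be positive.*

*(a) $V_j$ is a Jordan domain containing $a_j$. We have $u\le u(\zeta)$ on $\Gamma_1$ and $u\le-u(\zeta)$ on $\Gamma_2$. If $p\ne0$, equality holds only at $\zeta,\zeta^*$ and at $-\zeta,-\zeta^*$, respectively.*

*(b) Let $|p|\le p_0<1/2$ and $\mathcal Z=\{\zeta,\zeta^*,0,\infty\}$. There is $c=c(p_0)>0$ such that $\operatorname{dist}(z,-\Gamma_2)\ge c\operatorname{dist}(z,\mathcal Z)$ for $z\in\Gamma_1$.*

*Proof.* (a) Complex conjugation exchanges the indices 1 and 2, so it suffices to treat $V_1$. Put $z=e^{i(5\pi/6-\nu)}$, $y=1/\cos\nu$ and $\tau=\tan\nu$. Then
$$X=\frac{2-\sqrt3\,y}{2+\sqrt3\,y},\qquad \tau^2=y^2-1 .$$
The sector is the strip $0\le\operatorname{Re}\nu\le\pi/2$. The function $X$ maps its interior conformally onto the unit disc slit along $[7-4\sqrt3,1)$. Thus $V_1$ corresponds to the disc $|X|\le R:=|X(\zeta)|$, possibly slit, and is a Jordan domain containing $a_1$.

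The differentials of $\log r_1,\log r_2,\log r_3$ are $d\nu/\cos\nu$ times $\frac2{1-\sqrt3\tau}$, $-1$, $\frac2{1+\sqrt3\tau}$, respectively. If $\tau_0$ is the value of $\tau$ at $\zeta^*$, this gives
$$
\frac{dS}{d\log X}=\frac{\xi_3-\xi_1}2-\frac{\sqrt3\,\xi_2}4\Big(\tau+\frac{|\tau_0|^2}\tau\Big),\qquad
\frac{d\log Y}{d\log X}=\frac12+\frac{\sqrt3}4\Big(\tau-\frac1\tau\Big).\tag{4.2}
$$

By symmetry we may assume $\operatorname{Im}\nu>0$, so that $\operatorname{Im}\tau>0$. This half of $\Gamma_1$ begins with the arc $X=Re^{i\theta}$, $-\pi<\theta<0$, on which
$$\frac{du}{d\theta}=\frac{\sqrt3\,\xi_2}4\operatorname{Im}\tau\,\Big(1-\frac{|\tau_0|^2}{|\tau|^2}\Big).$$
As $\theta$ increases, $y$ runs from right to left along a semicircle with real center greater than 1. (For $R=1$ it runs along the imaginary axis towards 0.) Both $|y-1|$ and $|y+1|$ decrease strictly, and so does $|\tau|$. Hence $u$ increases strictly up to $\zeta^*$ and decreases strictly after it.

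If the arc ends on the slit, $\Gamma_1$ continues along the ray $\arg z=5\pi/6$. There $X$ is positive and decreasing, and $\tau$ is imaginary. By (4.2), $du=\frac12(\xi_3-\xi_1)\,d\log X\le0$. This proves (a).

(b) By (a), the curves $\Gamma_1$ and $-\Gamma_2$ meet only at $\zeta$ and $\zeta^*$ when $p\neq0$. The same holds for $p=0$, when they consist of four distinct rays. By compactness, we only need to compare points $z\in\Gamma_1$ and $z'\in-\Gamma_2$ that are both close to $\zeta$, or both close to $\zeta^*$.

If $\arg z=5\pi/6$ or $\arg z'=\pi/6$, their arguments differ by at least $\pi/6$, and the bound follows. Otherwise $|X(z)|=|X(\zeta)|$ and $|Y(z')|=|Y(\zeta)|$. The second derivative in (4.2) is not real off the unit circle, so $(\log|X|,\log|Y|)$ are local coordinates there. The two level curves therefore cross at an angle bounded away from zero. ∎

### 4.2. The bulk limit

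*Proof of Theorem B.* Choose a fixed $h$ so that every endpoint $x$ of the translated edges satisfies $x\ge x^0:=x^{(n)}-(h,h,h)$ in each coordinate. Put $N=n-3h$. Use the action and contours of the point $\xi=x^0/N$, and call its critical point $\zeta_n$. Then $\zeta_n\to\zeta$. Put $\Lambda=|J(x^0,\zeta_n)|$.

A difference $\nabla_eJ(\cdot,z)$ vanishes at $0$ and $\infty$. Hence, for the translated edges,
$$\nabla_eJ(\cdot,z)\,\frac{dz}z=J(x^0,z)\,\omega_e,\tag{4.3}$$
where $\omega_e$ is a rational 1-form, independent of $n$, with poles only at $a_1,a_2,a_3$. The contours stay a fixed distance from these poles.

Let $I_{jk}(e,f)$ be the double integral for $\nabla_e\nabla_fD_{jk}$, taken over $\Gamma_j\times\Gamma_k$ instead of small circles. We make two claims.

**Claim 1.** *We have $\nabla_e\nabla_fD_{jj}=I_{jj}$ and $\nabla_e\nabla_fG_{12}=I_{12}+K_{\zeta_n}(e,f)$.*

**Claim 2.** *The quantities $I_{12}$, $\Lambda^{-2}I_{11}$ and $\Lambda^2I_{22}$ tend to zero.*

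Multiply the rows and columns $(e,1)$ of $M$ by $\Lambda^{-1}$, and the rows and columns $(e,2)$ by $\Lambda$. This preserves the Pfaffian. By the claims, the blocks $11$ and $22$ tend to zero and the block $12$ tends to $K_\zeta$. The Pfaffian thus tends to $\det K_\zeta$.

Both claims use the following estimate. The contours are pieces of algebraic curves of bounded degree, so their length in any disc of radius $t$ is $O(t)$. Also $|\Pi(z,w)|=O(1/\operatorname{dist}(z,-w))$. By Lemma 4.1(b),
$$
\int_{\Gamma_2}|\Pi(z,w)|\,d\ell(w)=O\Big(\log\Big(2+\frac1{\operatorname{dist}(z,\mathcal Z)}\Big)\Big),\qquad z\in\Gamma_1.\tag{4.4}
$$
On $V_j\times V_j$ the function $\Pi$ is bounded, since $V_j$ lies in a sector of opening $\pi/2$.

*Proof of Claim 1.* Suppose first that $\zeta_n\ne0$ and $\pi/3<\arg\zeta_n<2\pi/3$. For $D_{jj}$, enlarging the circles to $\Gamma_j$ crosses no pole.

For $D_{12}$, first enlarge the $w$-circle to $\Gamma_2$. No pole is crossed, because $-a_1\notin V_2$. Next enlarge the $z$-circle to $\Gamma_1$. This crosses the pole $z=-w$ exactly when $-w\in V_1$, and the residue of $\Pi(z,w)J(x,z)J(y,w)\,dz/z$ there is $\kappa J(y-x,w)$.

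The curves $\Gamma_1$ and $-\Gamma_2$ cross only at $\zeta_n$ and $\zeta_n^*$, so $(-\Gamma_2)\cap V_1$ is a single arc. It lies in the sector $\pi/3<\arg z<2\pi/3$. It therefore passes $-a_2$ on the side of larger argument, and runs from $\zeta_n^*$ to $\zeta_n$. Subtracting the residues and putting $z=-w$ gives the term
$$\frac\kappa{2\pi i}\int_{\zeta_n}^{\zeta_n^*}\nabla_e\nabla_fJ(x-y,z)\frac{dz}z ,$$
and $\kappa/2\pi i=1/(4\sqrt3\,\pi)$.

For fixed edges this identity holds for the contours attached to any point of the open sector. By (4.3) and (4.4), it extends by continuity to the boundary rays and to the origin.

*Proof of Claim 2.* By Lemma 4.1(a), $|J(x^0,z)|\le\Lambda$ on $\Gamma_1$ and $|J(x^0,w)|\le\Lambda^{-1}$ on $\Gamma_2$. Fix a small $t>0$. By (4.4), the part of $I_{12}$ with $\operatorname{dist}(z,\mathcal Z)<t$ is $O(t\log(1/t))$, uniformly in $n$.

On the rest of $\Gamma_1$, the point $z$ is bounded away from $-\Gamma_2$ and from the critical points of $S$. Write
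$$J(x^0,z)\,\omega_e=\frac1N\,\frac{\omega_e}{dS}\;dJ(x^0,z)$$
and integrate by parts in $z$. This part is $O(1/N)$ for fixed $t$. Letting $n\to\infty$ and then $t\to0$ gives $I_{12}\to0$. The same argument, with $\Pi$ bounded, applies to $\Lambda^{-2}I_{11}$ and $\Lambda^2I_{22}$.

This proves both claims and the theorem. ∎

*Proof of the Corollary.* Let $e$ have type $k$, and let $j,l$ be the other two indices. By (3.2), the contribution of $C$ to $K_\zeta(e,e)$ is $\delta_{k3}$. The integrand is
$$2-\frac{r_j}{r_l}-\frac{r_l}{r_j}=\frac{12}{1+(z/a_k)^2+(a_k/z)^2}.$$
Put $\psi_k=\psi-2\pi k/3$. For $p\neq0$ and $|\psi|<\pi/3$, integration along the radial segment gives
$$
K_\zeta(e,e)=\delta_{k3}-\frac{\sqrt3}{2\pi}\int_{-2\beta}^{2\beta}\frac{d\sigma}{2\cosh(\sigma-i\psi_k)-1}
=\frac12+\frac1\pi\arctan\frac{2\cos\psi_k-\cosh2\beta}{\sqrt3\sinh2\beta}.
$$
The last two expressions have the same derivative in $\beta$ and the same limit as $\beta\to0$. Now substitute $2|p|\cos\psi_k=3\xi_k-1$ and $|p|^2=1-3(\xi_1\xi_2+\xi_2\xi_3+\xi_3\xi_1)$. Continuity and rotational symmetry cover the remaining points. ∎

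**Remark.** By (3.2), $C(d)$ is the average of $X^{d_1}Y^{-d_2}/P$ over a small torus. Let $\zeta\ne0$ lie in the open sector. Enlarge the torus to $|X|=|X(\zeta)|$, $|Y|=|Y(-\zeta)|$, first in $Y$ and then in $X$. The zeros of $P$ that are crossed are the points $(X(z),Y(-z))$ with $z\in(-\Gamma_2)\cap V_1$. On them,
$$\frac{d\log Y}{X\,\partial_XP}=-\kappa\frac{dz}z.$$
These residues give exactly the integral in Theorem B. So $K_\zeta$ is the double difference of the Fourier coefficients of $1/P$ on the larger torus, which is the kernel of [K2]. As $\zeta\to0$ the torus tends to the unit torus, and $K_0$ is the transfer current of the uniform spanning tree [BuP].

### 4.3. The frozen boundary

*Proof of Theorem C.* Use the action $S$ and the contours of the point $p=\frac12e^{i\psi_n}$. Then $\zeta=\zeta^*=e^{i(\pi-\psi_n)/2}$. All constants below are uniform for large $n$, because $\psi_n$ stays in a compact subset of $(-\pi/3,\pi/3)$. Put
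$$\epsilon=\Big(\frac{\cos(3\psi_n/2)}{2n}\Big)^{1/3},\qquad z=\zeta e^{i\epsilon Z},\qquad w=-\zeta e^{i\epsilon W}.$$

*Step 1: enlarging the contours.* By Lemma 4.1(a), the Jordan curves $\Gamma_1$ and $-\Gamma_2$ meet only at $\zeta$. Neither of the domains $V_1,-V_2$ contains the other, since $a_1\notin-V_2$ and $-a_2\notin V_1$. Hence $V_1\cap(-V_2)=\{\zeta\}$.

Moreover, $|X|<1$ on $V_1$ and $|Y|<1$ on $V_2$, so $1-X(z)Y(w)\neq0$ there. In Proposition 3.1 we may therefore use any simple contours around $a_1$ in $V_1\setminus\{\zeta\}$ and around $a_2$ in $V_2\setminus\{-\zeta\}$.

*Step 2: the contours near $\pm\zeta$.* Let $\delta=\epsilon Z$. By (4.1), $u-u(\zeta)=c\operatorname{Re}\delta^3+O(\delta^4)$ with $c>0$. To first order, $V_1$ is the half-plane $\operatorname{Re}\delta\ge0$.

Fix a small $\delta_0$. Replace the part of $\Gamma_1$ in $|\delta|<\delta_0$ by the two segments $\arg\delta=\pm\pi/3$ and two arcs of $|\delta|=\delta_0$. We still have $u<u(\zeta)$ away from $\zeta$. Indeed, on the arcs $u-u(\zeta)$ is negative for $\pi/3\le|\arg\delta|\le5\pi/12$. From there it increases until it reaches $\Gamma_1$, where it is negative by Lemma 4.1(a).

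Finally, cut off the tip along the line $\operatorname{Re}Z=1$. Modify $\Gamma_2$ in the same way, with segments $\arg W=\pm2\pi/3$ and a cut along $\operatorname{Re}W=-1$. On the resulting contours $|z+w|\ge c\epsilon$.

*Step 3: bounds.* By (4.1), applied to the point $b/(n-1)$, whose radius is $\frac12+s_n\epsilon^2$,
$$
\log\frac{J(b,z)}{J(b,\zeta)}=\frac{Z^3}3-s_nZ+O\big(\epsilon(1+|Z|^4)\big),\qquad |\delta|\le\delta_0.\tag{4.5}
$$
On the two segments the real part is at most $-c|Z|^3+O(1)$. On the remaining part of the contour it is at most $-cn+O(n^{1/3})$. The same bounds hold for $\log\big(J(b,w)J(b,\zeta)\big)$ on the second contour.

It follows that $\iint|B|\,|dz|\,|dw|=O(\epsilon)$. Every entry of the Pfaffian is $O(1/\epsilon)$. By Hadamard's inequality, the $m$th term in Proposition 3.1 is at most $c_1^m(2m)^{m/2}/m!$ for a constant $c_1$. This is summable, so we may take the limit term by term.

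*Step 4: the limit.* Put $\Phi(Z)=Z^3/3-sZ$. By (3.1) and (4.5), for fixed $Z$ and $W$,
$$
\epsilon B(z,w)\to\frac1{i\kappa}\,\frac{e^{\Phi(Z)-\Phi(W)}}{Z-W},\qquad
\epsilon\,\Pi(z,w)\to\frac\kappa{i(Z-W)},\qquad
\frac{dz\,dw}{zw}=-\epsilon^2\,dZ\,dW .
$$
The entries $\Pi(z_j,z_k)$ and $\Pi(w_j,w_k)$ are bounded, so after scaling the Pfaffian becomes a determinant. The $Z$-contour runs downwards and the $W$-contour upwards. Reversing the former and using dominated convergence, the $m$th term tends to
$$
\frac{(-1)^m}{m!}\int\!\cdots\!\int\det\Big[\frac1{Z_j-W_k}\Big]_{j,k=1}^m\ \prod_{l=1}^m\frac{e^{\Phi(Z_l)-\Phi(W_l)}}{Z_l-W_l}\,\frac{dZ_l\,dW_l}{(2\pi i)^2}.
$$
Since $\operatorname{Re}(Z-W)>0$, we may substitute
$$\frac{e^{-s(Z_l-W_l)}}{Z_l-W_l}=\int_s^\infty e^{-t_l(Z_l-W_l)}\,dt_l .$$
By (5.4), the result is the $m$th term of the series (5.5) for $F_2(s)$. ∎

## 5. Appendix

### 5.1. Gaussian fermions

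Let $\mathcal F$ be a vector space of even dimension, let $\Omega\in\Lambda^2\mathcal F^*$, and let $\int$ denote the top coefficient in $\Lambda\mathcal F^*$. The form $\Omega$ is nondegenerate exactly when $\int e^\Omega\ne0$. In that case put $\langle\alpha\rangle=\int\alpha e^\Omega/\int e^\Omega$. Wick's formula states that
$$\langle\alpha_1\cdots\alpha_{2m}\rangle=\operatorname{Pf}\big[\langle\alpha_j\alpha_k\rangle\big]_{j,k=1}^{2m},\qquad\alpha_j\in\mathcal F^*.\tag{5.1}$$
Contraction $\iota_f$ with $f\in\mathcal F$ is an odd derivation that lowers degree. So $\int\iota_f(\alpha e^\Omega)=0$, which gives
$$\alpha(f)=\langle\alpha\cdot\iota_f\Omega\rangle,\qquad\alpha\in\mathcal F^*.\tag{5.2}$$

Let $\mathsf D$ be a skew-symmetric matrix made of $2\times2$ blocks indexed by a finite set $R$. Let $\mathsf J$ be block diagonal with blocks $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Then
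$$\operatorname{Pf}(\mathsf J+\mathsf D)=\sum_{m\ge0}\frac1{m!}\sum_{v^1,\dots,v^m\in R}\operatorname{Pf}\big[\mathsf D(v^j,v^k)\big]_{j,k=1}^m.\tag{5.3}$$

### 5.2. The Tracy–Widom distribution

The Airy kernel is
$$K_{\rm Ai}(t,t')=\frac1{(2\pi i)^2}\iint\frac{e^{Z^3/3-tZ}}{e^{W^3/3-t'W}}\,\frac{dZ\,dW}{Z-W}.\tag{5.4}$$
Here $Z$ runs from $\infty e^{-i\pi/3}$ to $\infty e^{i\pi/3}$ in the right half-plane, and $W$ runs from $\infty e^{-2i\pi/3}$ to $\infty e^{2i\pi/3}$ in the left half-plane. The distribution function of [TW1] is
$$F_2(s)=\sum_{m\ge0}\frac{(-1)^m}{m!}\int_{[s,\infty)^m}\det\big[K_{\rm Ai}(t_j,t_k)\big]_{j,k=1}^m\,dt_1\cdots dt_m.\tag{5.5}$$
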